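\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{notation}{Notation}

\title{Pushback controls for the incompressible continuity equation and the relaxation of Arnold's distance in the plane}
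\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We regard the least action principle for a planar incompressible fluid as a state-constrained control problem for the continuity equation. On any bounded Lipschitz domain of $\R^2$, we prove that each generalized flow of finite action, in the sense of Brenier, is a limit of smooth area-preserving flows whose actions converge to its own. It follows that the $L^2$-relaxation of Arnold's distance coincides with Brenier's distance. This identity was known for the cube in dimension at least three, and was left open in dimension two by Ambrosio and Figalli. The proof combines a pushback control, a lamination of the phases, and short correcting controls used as needles.
\end{abstract}

\section{Introduction}

This paper concerns the control of the continuity equation
\begin{equation}\label{eq:continuity}
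\partial_t m+\diver(\alpha m)=0,\qquad \diver\alpha=0,
\end{equation}
in a bounded Lipschitz domain $D\subset\R^2$ of unit area, filled by an incompressible fluid. Here $m$ is the density of any marked portion of the fluid. The control is a smooth vector field $\alpha$, with flow $\Phi^\alpha_t$ and cost
\[
J(\alpha)=\int_0^1\!\int_D|\alpha(t,x)|^2\,dx\,dt .
\]
Arnold \cite{Arnold} interpreted the Euler equations as the geodesic equations of the associated distance, whose value between the identity and a map $g$ is
\[
\delta(g)=\inf\big\{J(\alpha)^{1/2}:\ \Phi^\alpha_1=g\big\}.
\]
This problem lacks compactness. Brenier \cite{Brenier89} replaced it by a convex one, in which each particle has its own control and incompressibility is a state constraint. A \emph{generalized flow} is a random curve $X$ such that
\begin{equation}\label{eq:constraint}
X_t\ \text{ is uniformly distributed in }D\qquad\forall t\in[0,1],
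\end{equation}
and its cost is $J(X)=\E\int_0^1|\dot X_t|^2dt$. Minimizing $J(X)^{1/2}$ with a prescribed law $\pi$ of $(X_0,X_1)$ defines Brenier's distance $\bar\delta(\pi)$. On the other hand, $\delta$ has a lower semicontinuous envelope $\delta_*$, which at a measure-preserving map $h$ is
\[
\delta_*(h)=\inf\Big\{\liminf_{n\to\infty}\delta(g_n):\ g_n\to h\ \text{in }L^2(D)\Big\}.
\]
One always has $\bar\delta\le\delta_*$. A strict inequality is called a \emph{gap}: it would mean that Brenier's model reaches costs which no classical motion can approach. We prove that in the plane there is no gap,
\begin{equation}\label{eq:nogap}
\delta_*=\bar\delta
\end{equation}
(Corollary \ref{cor:nogap}). More precisely, every generalized flow of finite cost is the limit in law of the flows of smooth controls $\alpha^n$ with $J(\alpha^n)\to J(X)$ (Theorem \ref{th:main}).

Two steps of our proof have analogues in, and take their names from, the treatment of state constraints for the continuity equation by Bagagiolo--Roman\`o \cite{BR}, which in turn adapts Soner \cite{Soner}. There, an inward \emph{pushback} field moves the mass away from the boundary of the constraint. It acts as a \emph{needle}, for a time proportional to the violation, after which the original control is resumed with a delay. The constraint \eqref{eq:constraint} is an equality, and we use two different controls for these two roles. A pushback frees some room, both near $\partial D$ and in the density bound, and this lets us replace $X$ by finitely many phases with piecewise constant velocities. We then separate the phases by successive laminations, until only one is present at most points. Finally we follow the mean velocity, and stop at regular times to apply a needle which returns the particles to their prescribed positions. The needle acts only near the small set where the phases are still mixed, so that its total cost is small.

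The closest results are due to Shnirelman and to Ambrosio--Figalli. For the cube of dimension $d\ge3$, Shnirelman \cite{Shn94} approximated generalized flows by smooth ones with convergence of the cost, keeping a smooth final map fixed. From this, Ambrosio--Figalli \cite[Section 5]{AF} deduced \eqref{eq:nogap} for $d\ge3$. For $d=2$ Shnirelman's statement is false, since $\bar\delta$ is bounded on the square while $\delta$ is not (Eliashberg--Ratiu \cite{ER}, Shnirelman \cite{Shn94}). Ambrosio and Figalli observe that these examples do not decide the matter for $\delta_*$, and they leave open both its nature and the occurrence of a gap in the plane. It is known that doubly stochastic measures are limits of volume-preserving diffeomorphisms for every $d\ge2$ (see Brenier--Gangbo \cite{BG}), but this does not identify the limiting cost.

To the best of our knowledge, \eqref{eq:nogap} has not been proved before for any planar domain. Several of the tools are borrowed. The reduction to finitely many phases by contraction and random translation, and the use of exchanges of adjacent squares, go back to Shnirelman \cite{Shn85,Shn94}. Our needle is a localized continuum version of the tile-and-flow routing scheme of Demaine--Fekete--Keldenich--Meijer--Scheffer \cite{DFKMS}. The sawtooth perturbation is the elementary step of convex integration; see M\"uller--\v{S}ver\'ak \cite{MS} and, for fluids, De Lellis--Sz\'ekelyhidi \cite{DLS}. The new point is that laminating two phases at a time needs only two space dimensions, and that the remaining error can be repaired by a needle at a cost governed by its volume.

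As for applications, many of the explicit and numerical minimizers of Brenier's problem are planar; see Brenier \cite{Brenier89}, Bernot--Figalli--Santambrogio \cite{BFS} and M\'erigot--Mirebeau \cite{MM}. Our theorem shows that they are limits of classical incompressible motions, with the same limiting cost. For background we refer to Arnold--Khesin \cite{AK} on the geometry of ideal fluids, and to Ambrosio--Gigli--Savar\'e \cite{AGS} on the continuity equation.

Section \ref{sec:setting} defines the distances and shows how relaxed controls are concatenated. Section \ref{sec:needle} constructs the needle. Section \ref{sec:phases} contains the pushback and the separation of the phases. The approximation theorem and \eqref{eq:nogap} are proved in Section \ref{sec:main}, and Section \ref{sec:comments} compares different terminal conditions. The Appendix treats rearrangements of a single square.

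\section{The incompressible continuity equation}\label{sec:setting}

We begin with the controls and the three distances. Subsection \ref{subsec:sorting} bounds the cost of rearrangements at a small scale, and Subsection \ref{subsec:concat} uses this bound to concatenate relaxed controls.

\begin{assumption}\label{ass:D}
The set $D\subset\R^2$ is open and bounded, has Lipschitz boundary, and has area $|D|=1$. The class $\mathcal A$ of controls consists of the fields $\alpha\in C^\infty([0,1]\times\R^2;\R^2)$ which are divergence-free in $x$ and vanish outside $[0,1]\times K$ for some compact $K\subset D$.
\end{assumption}

\noindent We put $\mathcal D:=\{\Phi_1^\alpha:\alpha\in\mathcal A\}$ and define $\delta$ on $\mathcal D$ as in the Introduction. By a change of time with almost constant speed, $\delta(g)$ is also the infimum of $\int_0^1\|\alpha(t,\cdot)\|_{L^2}dt$ over the same controls, and in both infima we may require $\alpha$ to vanish near $t=0$ and $t=1$. Thus controls can be concatenated, and $\delta(g\circ g')\le\delta(g)+\delta(g')$.

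\begin{notation}
A random variable is \emph{uniform} if its law is the Lebesgue measure on $D$. We denote by $\Pi$ the set of laws of pairs of uniform variables, with the narrow topology, and by $\mathcal S$ the set of measure-preserving Borel maps of $D$. For $f\in\mathcal S$, $\pi_f\in\Pi$ is the law of $(x,f(x))$ with $x$ uniform. Partitions and bijections are understood up to null sets.
\end{notation}

\begin{definition}
A \emph{generalized flow} is a random element $X$ of $H^1(0,1;\R^2)$ satisfying \eqref{eq:constraint} and $J(X):=\E\int_0^1|\dot X_t|^2dt<\infty$. For $\pi\in\Pi$, with $\inf\emptyset=+\infty$, we set
\begin{align*}
\bar\delta(\pi)&:=\inf\big\{J(X)^{1/2}:\ X\text{ is a generalized flow and }(X_0,X_1)\text{ has law }\pi\big\},\\
\delta_*(\pi)&:=\inf\Big\{\liminf_{n\to\infty}\delta(g_n):\ g_n\in\mathcal D,\ \pi_{g_n}\to\pi\Big\}.
\end{align*}
If $(X,Y)$ has law $\pi$, we write $\delta_*(X,Y)$ for $\delta_*(\pi)$.
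\end{definition}

\begin{remark}\label{rem:facts}
We shall use the following standard facts.
\begin{enumerate}
\item[i)] For $f_n,f\in\mathcal S$, one has $\pi_{f_n}\to\pi_f$ if and only if $f_n\to f$ in $L^2(D)$. Composition is jointly continuous on $\mathcal S$ for this convergence. Both statements follow from Lusin's theorem.
\item[ii)] Between two Borel sets of equal area there is a measure-preserving bijection.
\item[iii)] By a diagonal argument, $\delta_*$ is lower semicontinuous on $\Pi$. Moreover $\delta_*(\pi_g)\le\delta(g)$ for $g\in\mathcal D$.
\item[iv)] Generalized flows with bounded cost are tight in $C([0,1];\overline D)$. Their limits in law are generalized flows, and $J$ is lower semicontinuous. Each $\alpha\in\mathcal A$ defines the generalized flow $X^\alpha_t:=\Phi_t^\alpha(x)$, with $x$ uniform, and $J(X^\alpha)=J(\alpha)$. Consequently $\bar\delta\le\delta_*$.
\end{enumerate}
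\end{remark}

\subsection{Rearrangements inside small squares}\label{subsec:sorting}

\begin{proposition}\label{prop:sorting}
There is a universal constant $C_0$ with the following property. Let $(Q_j)$ be an at most countable family of disjoint open squares in $D$, with sides at most $R$ and union $U$. Let $X,Y$ be uniform and suppose that, almost surely, either $X=Y$ or $X$ and $Y$ lie in the same $Q_j$. Then
\[
\delta_*(X,Y)\le C_0R\,|U|^{1/2}.
\]
\end{proposition}

\begin{proof}
The restriction of the law of $(X,Y)$ to $Q_j\times Q_j$ has both marginals equal to the Lebesgue measure on $Q_j$. If the family is finite, apply Proposition \ref{prop:appendix} in all the squares at the same time. The resulting controls vanish outside $U$ and are bounded by $C_0R$. If the family is infinite, replace $Y$ by $X$ on the event $\{X\in\bigcup_{j>n}Q_j\}$, let $n\to\infty$, and use lower semicontinuity.
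\end{proof}

\subsection{Concatenation of relaxed controls}\label{subsec:concat}

The next result lets us work on each time interval separately, without losing the correlations between different times.

\begin{proposition}\label{prop:concat}
Let $X_0,\dots,X_N$ be uniform, with $\delta_*(X_{k-1},X_k)<\infty$ for each $k$. There are maps $h^n_k\in\mathcal D$ such that $\limsup_n\delta(h_k^n)\le\delta_*(X_{k-1},X_k)$ and, for $x$ uniform,
\[
\big(x,\ h_1^n(x),\ \dots,\ h_N^n\circ\dots\circ h_1^n(x)\big)\longrightarrow(X_0,\dots,X_N)\qquad\text{in law}.
\]
In particular,
\begin{equation}\label{eq:triangle}
\delta_*(X_0,X_N)\le\sum_{k=1}^N\delta_*(X_{k-1},X_k).
\end{equation}
\end{proposition}

\begin{proof}
Fix $R>0$ and partition $D$ into countably many open squares with sides at most $R$. For a word $w=(Q_0,\dots,Q_N)$ of such squares, let $p(w):=\Prob(X_k\in Q_k\ \forall k)$. Since $X_k$ is uniform, for each $k$ we can partition $D$ into Borel sets $A^k_w\subset Q_k$ of area $p(w)$. Let $f_k\in\mathcal S$ be a bijection which maps $A_w^{k-1}$ onto $A^k_w$ for all $w$. The sequence $(x,f_1(x),\dots,f_N\circ\dots\circ f_1(x))$ follows the word $w$ with probability $p(w)$. Hence it converges in law to $(X_0,\dots,X_N)$ as $R\to0$. By Remark \ref{rem:facts}, item i), and a diagonal argument, it suffices to show that $f:=f_k$ is the $L^2$-limit of maps $h_n\in\mathcal D$ with
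\begin{equation}\label{eq:concat}
\limsup_n\delta(h_n)\le\delta_*(X_{k-1},X_k)+2C_0R .
\end{equation}

Take $g_n\in\mathcal D$ such that $\pi_{g_n}$ converges to the law of $(X_{k-1},X_k)$ and $\delta(g_n)\to\delta_*(X_{k-1},X_k)$. The boundaries of the squares are negligible, so for each pair of squares
\[
|Q\cap g_n^{-1}(Q')|\to\Prob(X_{k-1}\in Q,\ X_k\in Q')=|Q\cap f^{-1}(Q')|.
\]
By Scheff\'e's lemma this convergence holds in $\ell^1$ with respect to $(Q,Q')$. Choose sets $B^n_{QQ'}\subset Q\cap f^{-1}(Q')$ and $\tilde B^n_{QQ'}\subset Q\cap g_n^{-1}(Q')$, both of area $\min\{|Q\cap f^{-1}(Q')|,|Q\cap g_n^{-1}(Q')|\}$. The union $B^n$ of the sets $B^n_{QQ'}$ satisfies $|B^n|\to1$.

Let $s_n\in\mathcal S$ be a bijection which preserves every square and maps each $B^n_{QQ'}$ onto $\tilde B^n_{QQ'}$. On $g_n(s_n(B^n))$, the map $f\circ(g_n\circ s_n)^{-1}$ is injective, preserves the measure, and keeps each point in its own square. It therefore extends to a bijection $s_n'\in\mathcal S$ which preserves every square. By construction,
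\[
s_n'\circ g_n\circ s_n=f\qquad\text{on }B^n .
\]
Proposition \ref{prop:sorting} gives $\delta_*(\pi_{s_n}),\,\delta_*(\pi_{s_n'})\le C_0R$. Approximating $s_n$ and $s_n'$ in $L^2$ by elements of $\mathcal D$, we find $h_n\in\mathcal D$ with
\[
\|h_n-s_n'\circ g_n\circ s_n\|_{L^2}\le\tfrac1n,\qquad\delta(h_n)\le\delta(g_n)+2C_0R+\tfrac1n .
\]
Thus $h_n\to f$ in $L^2$ and \eqref{eq:concat} holds.
\end{proof}

\section{The correction of the trajectories}\label{sec:needle}

This section constructs the needle. It removes an error of size $r$ at a cost proportional to $r$, and it acts only near the set where the error occurs. In Subsection \ref{subsec:follow} we use it to follow a generalized flow whose velocity is single-valued at most points.

\begin{lemma}\label{lemma:needle}
There are universal constants $c_0,C_1$ with the following property. Let $X,Y$ be uniform, $r>0$, and $E\subset D$ a Borel set. Suppose that, almost surely, $|X-Y|\le r$, and $X=Y$ whenever $X\notin E$. If $E^*:=\{z:\dist(z,E)\le c_0r\}$ is contained in $D$, then
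\[
\delta_*(X,Y)\le C_1r\,|E^*|^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $R:=\Lambda r$, where the universal constant $\Lambda\ge4$ will be fixed below, and let $c_0:=2\Lambda+1$. Tile the plane by the \emph{bricks}
\[
R\big((i+j/2,\,j)+(0,1)^2\big),\qquad i,j\in\mathbb Z,
\]
and let $\Sigma$ be the union of their boundaries. Each brick has six neighbours, and shares with each of them an edge of length at least $R/2$. Two distinct bricks which are not neighbours are at distance at least $R/2>r$. Let $U$ be the union of the bricks which meet $\{\dist(\cdot,E)\le r\}$, so that $\overline U\subset E^*$. Almost surely, $X\ne Y$ implies $X,Y\in U$.

Set $f(Q,Q'):=\Prob(X\in Q,\,Y\in Q')$. If $Q\ne Q'$ and $f(Q,Q')>0$, then $Q$ and $Q'$ are neighbours contained in $U$. Moreover $f(Q,Q')\le4rR$, because on this event $X$ is within $r$ of $\partial Q$. Since $X$ and $Y$ have the same law,
\begin{equation}\label{eq:balance}
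\sum_{Q'\ne Q}f(Q,Q')=\sum_{Q'\ne Q}f(Q',Q)\qquad\text{for every brick }Q.
\end{equation}

We first build a smooth flow which transfers exactly these areas. For two neighbours, assign one of the two trisection points of their common edge to the ordered pair $(Q,Q')$, and the other to $(Q',Q)$. Let $p$ be the point assigned to $(Q,Q')$, and $\nu$ the unit normal to the edge pointing into $Q'$. Denote the centres of the bricks by $z_Q,z_{Q'}$, and let $c:[0,1]\to\R^2$ be the polygonal path with vertices
\[
z_Q,\qquad p-\tfrac{R}{10}\nu,\qquad p+\tfrac R{10}\nu,\qquad z_{Q'} .
\]
Fix a smooth radial function $\beta$ supported in the ball of radius $R/100$, with $\int\beta=1$ and $0\le\beta\le CR^{-2}$, and define
\[
b_{QQ'}(z):=\int_0^1\beta(z-c(\sigma))\,c'(\sigma)\,d\sigma .
\]
This field is smooth and supported in the interior of $\overline Q\cup\overline{Q'}$. It is bounded by $C/R$, and
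\[
\diver b_{QQ'}=\beta(\cdot-z_Q)-\beta(\cdot-z_{Q'}).
\]
By \eqref{eq:balance}, the sum over ordered pairs of neighbours
\[
\alpha:=\sum_{(Q,Q')}f(Q,Q')\,b_{QQ'}
\]
is divergence-free. It is supported in $\overline U$, and $|\alpha|\le C'r$ with $C'$ universal and independent of $\Lambda$. We fix $\Lambda:=\max\{4,100C'\}$, so that $|\alpha|\le R/100$. The time-one map $g$ of $\alpha$ belongs to $\mathcal D$, and $\delta(g)\le C'r|U|^{1/2}$.

The first and last segments of each path are at distance at least $R/10$ from $\Sigma$. The trisection points are at distance at least $R/6$ from each other and from the corners of the bricks. Hence, within distance $R/50$ of $\Sigma$, the field $\alpha$ vanishes except in disjoint rectangles, one around each trisection point. In the rectangle of $(Q,Q')$, with tangential and normal coordinates $(s,y)$ centred at $p$, we have
\[
\alpha=f(Q,Q')\,\bar\beta(s)\,\nu,\qquad\bar\beta(s):=\int_\R\beta(s,y)\,dy .
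\]
A trajectory of duration one which touches $\Sigma$ stays within $R/100$ of it. So it is either at rest, or crosses one edge in the normal direction at constant speed. Up to a null set, the points of $Q$ that $g$ sends into $Q'$ are therefore those with $-f(Q,Q')\bar\beta(s)<y<0$. We obtain
\begin{equation}\label{eq:matrix}
|Q\cap g^{-1}(Q')|=f(Q,Q')\qquad\text{for all bricks }Q,Q'\subset U,
\end{equation}
where the case $Q'=Q$ follows by taking the complement in $Q$.

It remains to choose which particles cross the edges. On an enlarged probability space, set $X':=X$ if $X\notin U$. Conditionally on $(X,Y)\in Q\times Q'$ with $Q\subset U$, let $X'$ be uniformly distributed in $Q\cap g^{-1}(Q')$. By \eqref{eq:matrix}, $X'$ is uniform, and so is $Y':=g(X')$. The variables $X$ and $X'$ are equal or lie in the same brick of $U$, and the same is true of $Y'$ and $Y$. Now \eqref{eq:triangle} and Proposition \ref{prop:sorting} give
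\[
\delta_*(X,Y)\le\delta_*(X,X')+\delta(g)+\delta_*(Y',Y)\le(2C_0\Lambda+C')\,r\,|U|^{1/2}.\qedhere
\]
\end{proof}

\subsection{Flows with one velocity at most points}\label{subsec:follow}

\begin{proposition}\label{prop:follow}
Let $X$ be a generalized flow, $M>0$, $K\subset D$ a compact set, $O\subset(0,1)\times D$ an open set, and $w:O\to\R^2$ a locally constant function. Suppose that, almost surely and for a.e.\ $t$,
\[
|\dot X_t|\le M,\qquad\dot X_t=0\ \text{ if }X_t\notin K,\qquad\dot X_t=w(t,X_t)\ \text{ if }(t,X_t)\in O .
\]
Then
\[
\delta_*(X_0,X_1)\le J(X)^{1/2}+2C_1M\,\big|((0,1)\times D)\setminus O\big|^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $\bar v(t,x):=\E[\dot X_t\mid X_t=x]$, extended by zero outside $(0,1)\times D$. Then $|\bar v|\le M$ and $\|\bar v\|_{L^2}^2\le J(X)$. Moreover $\bar v=0$ for $x\notin K$, and $\bar v=w$ a.e.\ in $O$. For $\zeta\in C_c^\infty((0,1)\times\R^2)$, the constraint \eqref{eq:constraint} gives
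\[
0=\E\int_0^1\frac{d}{dt}\zeta(t,X_t)\,dt=\int_0^1\!\int_D\bar v\cdot\nabla\zeta\,dx\,dt,
\]
so $\bar v$ is divergence-free in $x$.

Let $\tau:=1/N$ and $t_k:=k\tau$. Let $\alpha$ be the convolution of $\bar v$ with a standard mollifier supported in the ball of radius $\tau$ of $\R^3$. For large $N$ we have $\alpha\in\mathcal A$, $|\alpha|\le M$ and $J(\alpha)\le J(X)$. Let $g_k$ be the flow map of $\alpha$ from time $t_k$ to time $t_{k+1}$, and let $Y_k:=g_k(X_{t_k})$. This variable is uniform, and $|Y_k-X_{t_{k+1}}|\le2M\tau$.

Put $\rho:=\dist(\cdot,\R^3\setminus O)$ and
\[
E_k:=\big\{x:\ \dist(x,K)\le\tau,\ \ \rho(t_k,x)\le(M+2)\tau\big\}.
\]
We claim that $Y_k=X_{t_{k+1}}$ if $X_{t_k}\notin E_k$. Indeed, if $\dist(X_{t_k},K)>\tau$, both $X$ and the trajectory of $\alpha$ are at rest. If $\rho(t_k,X_{t_k})>(M+2)\tau$, then $w$ equals a constant $w_0$ on the ball of radius $(M+2)\tau$ around $(t_k,X_{t_k})$, and $\alpha=w_0$ on the concentric ball of radius $(M+1)\tau$. The graphs of both curves remain in the smaller ball during $[t_k,t_{k+1}]$, so they are the same segment.

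Apply Lemma \ref{lemma:needle} to $(Y_k,X_{t_{k+1}})$, with $r=2M\tau$ and $E=g_k(E_k)$. The corresponding set $E^*$ lies in the closed $(2c_0+1)M\tau$-neighbourhood $G_k$ of $E_k$, and $G_k\subset D$ for large $N$. By \eqref{eq:triangle} and the Cauchy--Schwarz inequality,
\begin{align*}
\delta_*(X_0,X_1)&\le\sum_{k=0}^{N-1}\Big(\int_{t_k}^{t_{k+1}}\|\alpha(t,\cdot)\|_{L^2}\,dt+2C_1M\tau\,|G_k|^{1/2}\Big)\\
&\le J(X)^{1/2}+2C_1M\Big(\sum_{k=0}^{N-1}\tau|G_k|\Big)^{1/2}.
\end{align*}
On $(t_k,t_{k+1})\times G_k$ we have $\rho\le C_M\tau$, with $C_M$ independent of $k$ and $N$. The last sum is thus at most the volume of $\{(t,x)\in(0,1)\times D:\rho(t,x)\le C_M\tau\}$. Since $O$ is open, this volume tends to $|((0,1)\times D)\setminus O|$ as $N\to\infty$.
\end{proof}

\section{The pushback and the separation of the phases}\label{sec:phases}

Our next task is to bring an arbitrary generalized flow within the scope of Proposition \ref{prop:follow}. We do this in Eulerian variables, using the following class of solutions.

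\begin{definition}\label{def:poly}
A \emph{polyhedral flow} is a finite family $(m_i,v_i)_{i\in I}$ of bounded Borel densities $m_i\ge0$ and velocities $v_i$ on $(0,1)\times D$, extended by zero for $x\notin D$, such that:
\begin{enumerate}
\item[i)] $\sum_im_i=1$ in $(0,1)\times D$, and $\partial_tm_i+\diver(m_iv_i)=0$ in the sense of distributions in $(0,1)\times\R^2$;
\item[ii)] all the $v_i$ vanish for $x$ outside a compact set $K\subset D$;
\item[iii)] $(0,1)\times K$ is partitioned into finitely many open convex polytopes, called \emph{cells}, on each of which all the $m_i$ and $v_i$ are constant.
\end{enumerate}
Its cost is $J(m,v):=\sum_i\iint m_i|v_i|^2$. The pair $(m_i,v_i)$ is the $i$-th \emph{phase}, and it is \emph{present} where $m_i>0$.
\end{definition}

\noindent Each $t\mapsto m_i(t,\cdot)$ has a narrowly continuous representative on $[0,1]$ \cite[Lemma 8.1.2]{AGS}. In particular each phase has an initial density and a constant mass.

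\subsection{The pushback}

Since $\partial D$ is Lipschitz, it is covered by finitely many balls $B_j$ for which there are vectors $\xi_j$ such that $z+t\xi_j\in D$ whenever $z\in\overline D\cap2B_j$ and $0<t\le t_0$. Choose $0\le\varphi_j\in C_c^\infty(B_j)$ with $\sum_j\varphi_j>0$ on $\partial D$, and define the \emph{pushback control} $a_p:=\sum_j\varphi_j\xi_j$. Adding the vectors $\kappa\varphi_j(z)\xi_j$ to $z$ one at a time, we see that
\begin{equation}\label{eq:pushback}
(\id+\kappa a_p)(\overline D)\subset D\qquad\text{for all small }\kappa>0 .
\end{equation}
For convex $D$ one could use instead the field $x_D-x$ with $x_D\in D$, as in \cite{BR}.

\begin{lemma}\label{lemma:pushback}
Let $X$ be a generalized flow and $\eps>0$. There are a polyhedral flow $(m_i,v_i)_{0\le i\le n}$, with masses $q_i$, piecewise affine curves $\gamma_1,\dots,\gamma_n$, and disjoint events $\Omega_1,\dots,\Omega_n$ such that:
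\begin{enumerate}
\item[i)] $J(m,v)^{1/2}\le J(X)^{1/2}+\eps$ and $q_0\le\eps$;
\item[ii)] for $i\ge1$, the initial density of the $i$-th phase is supported within $\eps$ of $\gamma_i(0)$, and $v_i(t,x)=\dot\gamma_i(t)$ where $m_i>0$;
\item[iii)] for $i\ge1$, $\Prob(\Omega_i)\ge q_i$ and $\|X-\gamma_i\|_\infty\le\eps$ on $\Omega_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose small parameters $\kappa\ge\sigma\ge\eta>0$, in this order. The letter $c$ denotes a constant depending only on $a_p$.

Let $Z_t:=X_t+\kappa a_p(X_t)$. Then $\|Z-X\|_\infty\le c\kappa$ and $|\dot Z_t|\le(1+c\kappa)|\dot X_t|$. The law $\mu$ of $Z_t$ does not depend on $t$ and has density at most $1+c\kappa$. With $\lambda:=1-(c+2)\kappa$, we have
\begin{equation}\label{eq:slack}
\lambda\mu\le1-2\kappa .
\end{equation}
By \eqref{eq:pushback}, $Z$ takes values in a compact subset of $D$. Choose $\sigma$ so that this set is at distance more than $4\sigma$ from $\partial D$. Let $k:=\sigma^{-2}\mathbf 1_{[-\sigma/2,\sigma/2]^2}$ and
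\[
u(t,x):=\lambda\,\E\big[\dot Z_t\,k(x-Z_t)\big].
\]
This field belongs to $L^2$, vanishes for $x$ outside a compact subset of $D$, and satisfies $\diver u=-\lambda\,\partial_t(k*\mu)=0$.

There is a divergence-free field $\tilde u$, constant on finitely many polytopes and zero for $x$ outside a compact subset of $D$, with $\|\tilde u-u\|_{L^2}\le\kappa$. To obtain it, mollify $u$ and write the result as $\nabla^\perp\psi$ with $\psi$ smooth on $[0,1]\times\R^2$. Then freeze $\psi$ on short time intervals and interpolate it affinely on a fine regular triangulation. The interpolant is constant on every triangle on which $\nabla\psi$ vanishes.

Piecewise affine curves are dense in the separable space $H^1(0,1;\R^2)$. Hence we can partition the probability space into events $\Omega_0,\dots,\Omega_n$, with probabilities $p_i$, and find piecewise affine curves $\gamma_1,\dots,\gamma_n$ such that
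\[
p_0\le\eta,\qquad\E\big[\mathbf 1_{\Omega_0}\|\dot Z\|_{L^2}\big]\le\eta,\qquad\|Z-\gamma_i\|_\infty+\|\dot Z-\dot\gamma_i\|_{L^2}\le\eta\ \text{ on }\Omega_i\quad(i\ge1).
\]
We may assume $p_i>0$ for $i\ge1$. For such $i$ define
\[
m_i(t,x):=\lambda p_i\,k(x-\gamma_i(t)),\qquad v_i(t,x):=\dot\gamma_i(t)\,\mathbf 1_{\{m_i>0\}},
\]
and put $j:=\sum_{i\ge1}m_iv_i$. Each of these phases is a translating square, so it solves the continuity equation. By \eqref{eq:slack}, for small $\eta$,
\[
\sum_{i\ge1}m_i(t,x)\le\frac{\lambda}{\sigma^2}\,\mu\Big(x+\big[-\tfrac\sigma2-\eta,\tfrac\sigma2+\eta\big]^2\Big)\le(1-2\kappa)\Big(1+\frac{2\eta}\sigma\Big)^2\le1-\kappa .
\]
By Minkowski's inequality, again for small $\eta$,
\[
\|j-u\|_{L^2}\le2\eta\|k\|_{L^2}+\E\|\dot Z\|_{L^2}\,\sup_{|z|\le\eta}\|k(\cdot-z)-k\|_{L^2}\le\kappa .
\]
The remaining room is given to one more phase: in $(0,1)\times D$, set
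\[
m_0:=1-\sum_{i\ge1}m_i\ge\kappa,\qquad v_0:=\frac{\tilde u-j}{m_0}.
\]
Since $\diver\tilde u=0$, this phase also solves the continuity equation. All these functions are locally constant outside finitely many planes of $\R^3$. We therefore have a polyhedral flow, with $K$ a finite union of closed squares in $D$ containing the spatial supports of $\tilde u,m_1,\dots,m_n$.

Finally $q_i=\lambda p_i$ for $i\ge1$, so $q_0\le(c+3)\kappa$, and
\[
J(m,v)\le\frac{\|\tilde u-j\|_{L^2}^2}{\kappa}+\sum_{i\ge1}p_i\|\dot\gamma_i\|_{L^2}^2\le4\kappa+\big((1+c\kappa)J(X)^{1/2}+\eta\big)^2 .
\]
All three assertions follow if $\kappa$ is small enough.
\end{proof}

\subsection{The lamination}

Two phases with different velocities can slide past each other in thin lanes, parallel to their relative velocity. We separate them in this way while leaving all the other phases untouched, and then repeat the operation inside each lane.

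\begin{lemma}\label{lemma:lamination}
Let $(m_i,v_i)_{i\in I}$ be a polyhedral flow and $\eps>0$. There is a polyhedral flow $(m_i',v_i')_{i\in I}$, with the same set $K$ and the same initial densities, such that:
\begin{enumerate}
\item[i)] $m_i'=0$ where $m_i=0$, and $|v_i'-v_i|\le\eps$;
\item[ii)] $J(m',v')^{1/2}\le J(m,v)^{1/2}+\eps$;
\item[iii)] the cells in which more than one phase is present have total volume at most $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be a cell in which two phases, say $1$ and $2$, are present. In this part of the proof $m_1,m_2,v_1,v_2$ denote their constant values in $P$. Choose a unit vector $\nu\in\R^2$ orthogonal to $v_1-v_2$, and put $\omega:=\nu\cdot v_1=\nu\cdot v_2$.

For a Lipschitz function $\phi$ on $\R^3$ and a constant vector $v$, the identity
\begin{equation}\label{eq:identity}
\partial_t(\partial_\nu\phi)+\diver\big(v\,\partial_\nu\phi-(\partial_t\phi+v\cdot\nabla\phi)\,\nu\big)=0
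\end{equation}
holds in the sense of distributions. Let $\phi$ vanish outside $P$, and replace the two phases in $P$ by
\begin{equation}\label{eq:perturb}
\begin{aligned}
m_1'&:=m_1+\partial_\nu\phi,&\qquad m_1'v_1'&:=m_1'v_1-(\partial_t\phi+v_1\cdot\nabla\phi)\,\nu,\\
m_2'&:=m_2-\partial_\nu\phi,&\qquad m_2'v_2'&:=m_2'v_2+(\partial_t\phi+v_2\cdot\nabla\phi)\,\nu .
\end{aligned}
\end{equation}
The sum of the densities is unchanged, and so is the integral of each density over $P$. By \eqref{eq:identity} the continuity equations still hold. The initial densities are also unchanged, because \eqref{eq:identity} holds in all of $\R^3$ and $\phi=0$ for $t\le0$.

Let $s:\R\to[0,\infty)$ be a continuous periodic sawtooth function, with slopes $m_2$ and $-m_1$ and with $\min s=0$. Let $\rho_P:=\dist(\cdot,\R^3\setminus P)$ and $0<\eta<\frac12\min\{m_1,m_2\}$. We take
\[
\phi(t,x):=\min\big\{s(\nu\cdot x-\omega t),\ \eta\,\rho_P(t,x)\big\}.
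\]
Since $P$ is a convex polytope, $\phi$ is affine on each of finitely many convex polytopes partitioning $P$. These are the new cells, and we choose them so that in each one the minimum is attained throughout by the same term.

Where the first term attains the minimum, $\partial_t\phi+v_i\cdot\nabla\phi=0$ for $i=1,2$, and we keep $v_i'=v_i$. There $\partial_\nu\phi\in\{m_2,-m_1\}$, so one of $m_1',m_2'$ is zero and the other is $m_1+m_2$. The number of phases present has dropped by one.

We call the other new cells \emph{exceptional}. In them $|\nabla_{t,x}\phi|\le\eta$, so that
\[
m_i'\ge\frac{m_i}2,\qquad|v_i'-v_i|\le\frac{2\eta(1+|v_i|)}{m_i}\qquad(i=1,2).
\]
Fix $\eta$ so that the last quantity is at most $\eps$. The exceptional cells lie in $P\cap\{\rho_P\le\max s/\eta\}$. Their volume is therefore as small as we wish if the period of $s$ is small.

Now perform $\#I-1$ rounds. In each round, apply this construction to every cell which contains at least two phases and has not been declared exceptional. Choose the periods so that the new exceptional cells have total volume at most $\eps/\#I$ in each round. At the end each non-exceptional cell contains one phase, which proves iii). No phase is ever created where it was absent. A velocity changes only when a cell becomes exceptional, hence at most once at each point. This proves i).

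Finally, $v_i$ is constant on each original cell, and $m_i$ and $m_i'$ have the same integral over it. Therefore
\[
J(m',v')^{1/2}\le\Big(\sum_i\iint m_i'|v_i|^2\Big)^{1/2}+\eps=J(m,v)^{1/2}+\eps.\qedhere
\]
\end{proof}

\section{Approximation theorem and absence of a gap}\label{sec:main}

We can now prove the main results, under Assumption \ref{ass:D} alone. We start with the endpoints. To return to Lagrangian variables we use the superposition principle \cite[Theorem 8.2.1]{AGS}: if a narrowly continuous family $(\mu_t)_{t\in[0,1]}$ of finite measures on $\R^2$ solves the continuity equation with a bounded Borel velocity $v$, then there is a measure on curves, with time marginals $\mu_t$, concentrated on the absolutely continuous solutions of $\dot\gamma(t)=v(t,\gamma(t))$.

\begin{proposition}\label{prop:endpoints}
Every generalized flow $X$ satisfies $\delta_*(X_0,X_1)\le J(X)^{1/2}$.
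\end{proposition}

\begin{proof}
Fix $\eps\in(0,1)$. Let $(m_i,v_i)$, $q_i$, $\gamma_i$ and $\Omega_i$ be given by Lemma \ref{lemma:pushback}, and let $M:=1+\max_i\sup|v_i|$. Apply Lemma \ref{lemma:lamination} with the parameter $\eps':=(\eps/M)^2\le\eps$. The resulting polyhedral flow $(m_i',v_i')$ has speeds at most $M$.

Apply the superposition principle to each phase and add the resulting measures. The sum is the law of a random curve $X^\eps$. Since $\sum_im_i'=1$, the variable $X^\eps_t$ is uniform for a.e.\ $t$, and by continuity for all $t$. So $X^\eps$ is a generalized flow, and
\[
J(X^\eps)^{1/2}=J(m',v')^{1/2}\le J(X)^{1/2}+2\eps .
\]

Let $O$ be the union of $(0,1)\times(D\setminus K)$ and of the cells in which only one phase is present. Define $w:=0$ on the first set, and let $w$ be the velocity of that phase on each such cell. Almost every curve of the $i$-th phase spends zero time in $\{m_i'=0\}$. Thus $X^\eps$ satisfies the hypotheses of Proposition \ref{prop:follow}. The complement of $O$ in $(0,1)\times D$ has volume at most $\eps'$, and we obtain
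\begin{equation}\label{eq:final}
\delta_*(X_0^\eps,X_1^\eps)\le J(X)^{1/2}+2\eps+2C_1M\sqrt{\eps'}=J(X)^{1/2}+(2+2C_1)\eps .
\end{equation}

For $i\ge1$, almost every curve of the $i$-th phase starts within $\eps$ of $\gamma_i(0)$, and its velocity differs from $\dot\gamma_i$ by at most $\eps$. It therefore ends within $2\eps$ of $\gamma_i(1)$. These curves have total mass $q_i$. On the other hand $\|X-\gamma_i\|_\infty\le\eps$ on $\Omega_i$, where $\Prob(\Omega_i)\ge q_i$, and $\sum_{i\ge1}q_i\ge1-\eps$. Hence $(X_0^\eps,X_1^\eps)$ and $(X_0,X_1)$ can be coupled so that, with probability at least $1-\eps$, each component differs by at most $3\eps$. In particular $(X_0^\eps,X_1^\eps)\to(X_0,X_1)$ in law as $\eps\to0$. The conclusion follows from \eqref{eq:final} and the lower semicontinuity of $\delta_*$.
\end{proof}

\begin{theorem}\label{th:main}
For every generalized flow $X$ there are controls $\alpha^N\in\mathcal A$ such that
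\[
X^{\alpha^N}\to X\quad\text{in law in }C([0,1];\overline D),\qquad J(\alpha^N)\to J(X).
\]
\end{theorem}

\begin{proof}
Let $t_k:=k/N$. Applying Proposition \ref{prop:endpoints} to the restriction of $X$ to $[t_{k-1},t_k]$, rescaled to $[0,1]$, we get
\[
N\,\delta_*(X_{t_{k-1}},X_{t_k})^2\le\E\int_{t_{k-1}}^{t_k}|\dot X_t|^2dt .
\]
Take the maps $h_k^n$ given by Proposition \ref{prop:concat} for $X_{t_0},\dots,X_{t_N}$, with $n$ large. On $[t_{k-1},t_k]$, run an almost optimal control for $h_k^n$ which vanishes near the ends of the interval. Its cost is as close as we wish to $N\delta(h_k^n)^2$. In this way we obtain $\alpha^N\in\mathcal A$, and a coupling of $X^{\alpha^N}$ with $X$, such that
\[
J(\alpha^N)\le J(X)+\frac1N,\qquad\E\max_k\big|X^{\alpha^N}_{t_k}-X_{t_k}\big|\le\frac1N .
\]
On an interval of length $1/N$, a curve $\gamma\in H^1$ oscillates by at most $N^{-1/2}\|\dot\gamma\|_{L^2}$. Therefore
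\[
\E\big\|X^{\alpha^N}-X\big\|_\infty\le\frac1N+\frac{2\,(J(X)+1)^{1/2}}{\sqrt N}\longrightarrow0 .
\]
Finally, $\liminf_NJ(\alpha^N)\ge J(X)$ by Remark \ref{rem:facts}, item iv).
\end{proof}

\noindent Combining Proposition \ref{prop:endpoints} with Remark \ref{rem:facts}, items i) and iv), answers the question of Ambrosio and Figalli.

\begin{corollary}\label{cor:nogap}
One has $\delta_*(\pi)=\bar\delta(\pi)$ for every $\pi\in\Pi$. In particular, for every measure-preserving map $h$ of $D$,
\[
\inf\Big\{\liminf_{n\to\infty}\delta(g_n):\ g_n\in\mathcal D,\ g_n\to h\text{ in }L^2(D)\Big\}=\bar\delta(\pi_h).
\]
\end{corollary}

\begin{remark}
Assumption \ref{ass:D} uses a small class of controls. One may instead allow all smooth divergence-free fields whose flow preserves $\overline D$, as is customary for Arnold's problem. This can only decrease $\delta_*$, and the inequality $\bar\delta\le\delta_*$ remains true. Corollary \ref{cor:nogap} therefore holds for that class as well.
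\end{remark}

\section{Some comments on the terminal condition}\label{sec:comments}

We close by comparing three ways of prescribing the final state, in order to locate the difference between two and three dimensions.

The first is the \emph{exact} condition $\Phi_1^\alpha=h$, with $h\in\mathcal D$. Theorem \ref{th:main} cannot be strengthened to include it. On the unit square, Proposition \ref{prop:sorting} gives $\bar\delta\le\delta_*\le C_0$, whereas $\delta$ is unbounded on $\mathcal D$ \cite{ER,Shn94}. The obstruction is that a planar diffeomorphism records how often the particles have wound around each other.

The second is the \emph{approximate} condition $\|\Phi_1^\alpha-h\|_{L^2}\le\eps$. By Corollary \ref{cor:nogap}, the infimum of $J$ under this condition increases to $\bar\delta(\pi_h)^2$ as $\eps\downarrow0$. Thus the obstruction disappears once the tolerance is positive. In our construction the winding is absorbed in the thin boundary layers of Proposition \ref{prop:appendix}, where the shear is large but the speed stays bounded.

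The third is a \emph{terminal cost}. For every continuous $\psi:\Pi\to\R$, Theorem \ref{th:main} and Remark \ref{rem:facts}, item iv), give
\[
\inf_{\alpha\in\mathcal A}\big\{J(\alpha)+\psi(\pi_{\Phi_1^\alpha})\big\}=\min_X\big\{J(X)+\psi\big(\mathrm{law}(X_0,X_1)\big)\big\},
\]
where the minimum is over generalized flows. So the Bolza problem for \eqref{eq:continuity} has the same value as its generalized counterpart.

Our argument gives no rate of convergence, and the approximating controls need not solve the Euler equations. It also leaves open which generalized flows can be approximated, with their cost, under the exact terminal condition.

\appendix
\section{Appendix}
\renewcommand{\thetheorem}{A\arabic{theorem}}

The following statement was used in Proposition \ref{prop:sorting}. Its ingredients are classical (see \cite{Shn85,BG} for the exchanges of squares and \cite{ACG} for the routing). We give the proof because the bound on the speed must not depend on the accuracy.

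\begin{proposition}\label{prop:appendix}
There is a universal constant $C_0$ with the following property. Let $Q$ be an open square of side $R$, and let $\pi$ be a measure on $Q\times Q$ whose marginals are both the Lebesgue measure $\mathcal L_Q$ on $Q$. Then there are smooth divergence-free fields on $[0,1]\times\R^2$, compactly supported in $[0,1]\times Q$ and bounded by $C_0R$, whose time-one maps $g_n$ satisfy $(\id,g_n)_\#\mathcal L_Q\to\pi$ narrowly.
\end{proposition}

\begin{proof}
By scaling, assume $R=1$. Cut $Q$ into $l^2$ equal squares $P_i$. The matrix $\big(l^2\pi(P_i\times P_j)\big)$ is doubly stochastic. By Birkhoff's theorem it is a limit, as $q\to\infty$, of matrices $(N_{ij}/q^2)$, where the $N_{ij}$ are nonnegative integers with row and column sums $q^2$. Cut each $P_i$ into $q^2$ equal square \emph{tiles}, and choose a permutation of the tiles which sends $N_{ij}$ tiles of $P_i$ into $P_j$. If $l$ and then $q$ are large, every measure-preserving map $f$ which moves the tiles according to this permutation has $(\id,f)_\#\mathcal L_Q$ close to $\pi$. It is enough to approximate one such $f$ in $L^2$.

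The tiles form an $n\times n$ array, with $n=lq$. Draw one edge for each tile, joining its initial row to its final row. This bipartite multigraph is $n$-regular, so by K\"onig's theorem it is the union of $n$ perfect matchings. Move the tiles of the $k$-th matching along their rows to the $k$-th column, then along that column to their final rows, and then along these rows to their final places. Each of the three stages is a permutation within parallel lines of $n$ tiles. By the odd--even transposition sort \cite[Section 5.3.4]{Knuth}, each stage takes at most $n$ rounds of disjoint exchanges of adjacent tiles. We perform an exchange by the point reflection of the rectangle formed by the two tiles, and let $f$ be the composition of these at most $3n$ rounds.

It remains to approximate the reflection $z\mapsto-z$ of $T:=(-1,1)\times(-\frac12,\frac12)$ with bounded speeds. For an even integer $p$, let
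\[
\psi_p(z):=\big(z_1^p+(2z_2)^p\big)^{2/p}.
\]
This function is even, homogeneous of degree two, and smooth away from the origin. Its gradient is bounded on $\{\psi_p<1\}\subset T$, uniformly in $p$. The orbits of $\nabla^\perp\psi_p$ are the level curves, and they all have the period $\tau_p=|\{\psi_p<1\}|\le2$. By central symmetry, the flow at time $\tau_p/2$ is $z\mapsto-z$. For $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$, the field
\[
\tfrac12\,\tau_p\,\chi(\psi_p)\,\nabla^\perp\psi_p
\]
is smooth, divergence-free, compactly supported in $T$, and bounded by a universal constant. Its time-one map equals $-z$ wherever $\chi(\psi_p(z))=1$. This set fills $T$ up to an arbitrarily small area, for large $p$ and suitable $\chi$.

Rescale this field to tiles of side $1/n$ and to a time interval of length $1/(3n)$. Multiply it by a fixed smooth time profile of mean one, rescaled in the same way, which vanishes near the ends of the interval. The speed remains bounded by a universal constant. Run these fields simultaneously in the rectangles of each round, one round after another. For fixed $n$, Remark \ref{rem:facts}, item i), shows that the resulting time-one maps approximate $f$ in $L^2$.
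\end{proof}

\end{document}
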